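\documentclass{article}
\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{center}
{\LARGE A short proof of the central limit theorem started at a point for
reversible Markov chains}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\textbf{Abbreviated Title: Quenched CLT for reversible chains}

\bigskip

\begin{center}
Abstract
\end{center}

We give a short proof of the theorem of Cuny and Peligrad on the quenched
martingale approximation and CLT for additive functionals of reversible Markov
chains. The proof rests on a quadratic minimization problem and Doob's
inequality. It does not use the iterated logarithm in their spectral
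condition, and it yields the functional CLT as well. Thus the theorem of
Kipnis and Varadhan holds from almost every starting point.

\section{Introduction}

Kipnis and Varadhan (1986) showed that a centered, square integrable additive
functional of a stationary ergodic reversible Markov chain obeys the
invariance principle whenever the variance of its partial sums grows at most
linearly. In their Remark 1.7 they asked whether this remains true when the
chain starts from a fixed point, chosen outside a null set. A limit theorem
of this kind is called quenched.

Derriennic and Lin (2001 a) and Cuny (2011) obtained quenched theorems under
stronger spectral assumptions. Their results cover normal operators, for which
some strengthening is unavoidable. For reversible chains, Cuny and Peligrad
(2009) reduced the extra factor in the spectral condition to the square of an
iterated logarithm (Theorem \ref{CP} below). Barrera, Peligrad and Peligrad
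(2016) treated certain coboundaries. That paper and the survey by Peligrad
(2015) list the question of Kipnis and Varadhan as open, and we know of no
later solution.

The argument of Cuny and Peligrad establishes the almost sure convergence of a
sequence of approximating martingale differences, with a square integrable
supremum. This takes two chaining arguments and a Tauberian estimate, and it is
where the iterated logarithm arises. The mean of the partial sums is handled
separately, by the ergodic theorem for fractional coboundaries of Derriennic
and Lin (2001 b).

We need none of these steps. We show that the mean square displacement of a
function along the chain is bounded, from every starting point, by the ergodic
sums of one integrable function. To do so we approximate the function
uniformly, at each dyadic accuracy, by solving a minimization problem, and we
let the accuracy deteriorate as the chain runs. Theorem \ref{CP} follows by a
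density argument. So does the stronger Theorem \ref{MAIN}, which answers the
question of Kipnis and Varadhan for Markov chains.

Several ingredients have antecedents. The martingale is that of Kipnis and
Varadhan. Once integrated over the starting point, our displacement bound
becomes a known consequence of the forward-backward decomposition of Lyons and
Zheng (1988); see also Naor, Peres, Schramm and Sheffield (2006). Quenched
theorems were derived from maximal inequalities and density by Cuny and
Merlev\`{e}de (2014), among others. Our use of an obstacle problem was
suggested by the work of Ouyang, Spector and Stockdale (2026) on Riesz
transforms. Its minimal value is a variant of Peetre's $K$-functional (see
Bergh and L\"{o}fstr\"{o}m, 1976), and the weight in it plays the part of a
time change, a device used for quenched limits by Ba and Mathieu (2015).

Section 2 fixes the notation and states the results, which are proved in
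Section 3. Section 4 specializes them to random walks on compact groups. The
Appendix contains an elementary lemma on quadratic minimization.

\section{Definitions, Background and Results}

\subsection{Notations}

Let $(\xi_{n})_{n\in\mathbb{Z}}$ be a stationary ergodic Markov chain on a
measurable space $(S,\mathcal{A})$, with marginal law $\pi$ and transition
kernel $Q$. Put $\mathcal{F}_{n}=\sigma(\xi_{k},k\leq n)$. We write
$\mathbb{P}$, $\mathbb{E}$ for the stationary chain and $\mathbb{P}^{x}$,
$\mathbb{E}^{x}$ for the chain $(\xi_{n})_{n\geq0}$ started at $x$. An event
that depends on $(\xi_{n})_{n\geq0}$ and is almost sure under $\mathbb{P}$ is
almost sure under $\mathbb{P}^{x}$ for $\pi$-almost every $x$.

Functions on $S$ are real and measurable. The scalar product
$\langle\cdot,\cdot\rangle$ and the norms $\Vert\cdot\Vert_{p}$ refer to
$\pi$, and $\mathbb{L}_{0}^{2}(\pi)$ is the space of centered functions in
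$\mathbb{L}^{2}(\pi)$. For $f\in\mathbb{L}_{0}^{2}(\pi)$ let
$S_{n}=\sum_{k=1}^{n}f(\xi_{k})$. Define
\[
Lu=Qu-u,\qquad\Gamma(u)(x)=\int(u(y)-u(x))^{2}Q(x,dy),\qquad
\mathcal{E}(u)=-\langle Lu,u\rangle.
\]
By stationarity, $\int\Gamma(u)\,d\pi=2\mathcal{E}(u)$.

The chain is reversible when $Q$ is self-adjoint on $\mathbb{L}^{2}(\pi)$, or
equivalently when the measure $\mu(dx,dy)=\pi(dx)Q(x,dy)$ is symmetric. In that
case $\rho_{f}$ denotes the spectral measure of $f$, carried by $[-1,1]$.

\subsection{Background and Results}

The hypothesis of Kipnis and Varadhan is
\begin{equation}
\int_{-1}^{1}\frac{1}{1-t}\,\rho_{f}(dt)<\infty, \label{KV}
\end{equation}
and their limiting variance is
$\sigma_{f}^{2}=\int_{-1}^{1}\frac{1+t}{1-t}\,\rho_{f}(dt)$. The result that
we reprove is the following.

\begin{theorem}
\label{CP}(Cuny and Peligrad, 2009). Let the chain be stationary, ergodic and
reversible, and let $f\in\mathbb{L}_{0}^{2}(\pi)$ satisfy
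\begin{equation}
\int_{-1}^{1}\frac{(\log^{+}|\log(1-t)|)^{2}}{1-t}\,\rho_{f}(dt)<\infty.
\label{LL}
\end{equation}
Some $(\mathcal{F}_{n})$-martingale $(M_{n})$ with stationary ergodic
differences then satisfies $n^{-1}\mathbb{E}^{x}(S_{n}-M_{n})^{2}\rightarrow0$
for $\pi$-almost every $x$. Moreover, for $\pi$-almost every $x$, the law of
$S_{n}/\sqrt{n}$ under $\mathbb{P}^{x}$ converges to $N(0,\sigma_{f}^{2})$.
\end{theorem}

The numerator in (\ref{LL}) is at least $1$ when $1-t\leq e^{-e}$, so
(\ref{LL}) implies (\ref{KV}). Theorem \ref{CP} is therefore contained in the
next statement.

\begin{theorem}
\label{MAIN}Let the chain be stationary, ergodic and reversible, and let
$f\in\mathbb{L}_{0}^{2}(\pi)$ satisfy (\ref{KV}). Some
$(\mathcal{F}_{n})$-martingale $(M_{n})$ with stationary ergodic differences
then satisfies
\begin{equation}
\frac{1}{n}\,\mathbb{E}^{x}\max_{1\leq k\leq n}(S_{k}-M_{k})^{2}\rightarrow0
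\quad\text{for }\pi\text{-almost every }x\text{ and in }\mathbb{L}^{1}(\pi).
\label{APP}
\end{equation}
Moreover, for $\pi$-almost every $x$, the process
$(S_{[nt]}/\sqrt{n})_{0\leq t\leq1}$ converges in law under $\mathbb{P}^{x}$
to $\sigma_{f}W$ in the Skorohod space $D[0,1]$, where $W$ is a standard
Brownian motion.
\end{theorem}

Apart from textbook facts, the proof quotes two results, both valid without
reversibility.

\begin{enumerate}
\item[(A)] \textit{The maximal ergodic theorem} (Hopf, 1954). If $h\geq0$ is
$\pi$-integrable, then $\sup_{n\geq1}n^{-1}\sum_{k<n}Q^{k}h$ is finite
$\pi$-almost everywhere.

\item[(B)] \textit{The quenched CLT for martingales} (Derriennic and Lin,
2001 a, p.~520). Let $H\in\mathbb{L}^{2}(\mu)$ satisfy
$\int H(x,y)Q(x,dy)=0$ for $\pi$-almost every $x$. Put
$M_{n}=\sum_{k=1}^{n}H(\xi_{k-1},\xi_{k})$ and $\sigma^{2}=\int H^{2}d\mu$.
Then, for $\pi$-almost every $x$, $(M_{[nt]}/\sqrt{n})_{0\leq t\leq1}$
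converges in law under $\mathbb{P}^{x}$ to $\sigma W$.
\end{enumerate}

\section{Preparatory results and proof of the theorem}

Throughout this section $\delta$ ranges over the numbers $2^{j}$,
$j\in\mathbb{Z}$.

\subsection{A maximal inequality for general Markov chains}

Let $\chi$ be a bounded function. We say that $h:S\rightarrow[1,\infty]$
\textit{controls} $\chi$ if for every $\delta$ there are functions
$u_{\delta}$ and $v_{\delta}$ such that, everywhere on $S$,
\begin{equation}
|\chi-u_{\delta}|\leq\delta,\qquad\delta|Lu_{\delta}|\leq h,\qquad
\Gamma(u_{\delta})\leq h+Lv_{\delta},\qquad|v_{\delta}|\leq4\delta^{2}.
\label{CTRL}
\end{equation}
Thus $\chi$ is within $\delta$ of a function whose drift is at most
$h/\delta$, and whose mean square step is at most $h$ up to a bounded
coboundary.

\begin{proposition}
\label{MAX}If $h$ controls $\chi$, then for all $x\in S$ and $n\geq1$,
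\[
\mathbb{E}^{x}\max_{1\leq j\leq n}(\chi(\xi_{j})-\chi(\xi_{0}))^{2}
\leq C\sum_{k=0}^{n-1}Q^{k}h(x),\qquad C=552.
\]
\end{proposition}

\textbf{Proof.} Put $A_{k}=h(\xi_{0})+\dots+h(\xi_{k})$ and $A=A_{n-1}$. The
right side equals $C\,\mathbb{E}^{x}A$, which we may suppose finite. For $k<n$
let $\delta_{k}$ be the power of $2$ with
$\sqrt{A_{k}}\leq\delta_{k}<2\sqrt{A_{k}}$. It is determined by
$\xi_{0},\dots,\xi_{k}$ and is nondecreasing in $k$. With
$w_{\delta}=\chi-u_{\delta}$ we have, for $j\leq n$,
\begin{equation}
\chi(\xi_{j})-\chi(\xi_{0})
=\sum_{k<j}[w_{\delta_{k}}(\xi_{k+1})-w_{\delta_{k}}(\xi_{k})]
+\sum_{k<j}Lu_{\delta_{k}}(\xi_{k})+N_{j}, \label{DEC}
\end{equation}
where $N_{j}=\sum_{k<j}[u_{\delta_{k}}(\xi_{k+1})-Qu_{\delta_{k}}(\xi_{k})]$.

The first sum in (\ref{DEC}) telescopes on each interval of indices where
$\delta_{k}$ is constant. Its modulus is therefore at most
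$\sum_{\delta\leq\delta_{n-1}}2\delta\leq8\sqrt{A}$. The modulus of the second
sum is at most $\sum_{k<n}h(\xi_{k})/\sqrt{A_{k}}\leq2\sqrt{A}$.

Since $\mathbb{E}^{x}\delta_{k}^{2}<\infty$, the variables
$v_{\delta_{k}}(\xi_{i})$ are integrable and $(N_{j})_{j\leq n}$ is a square
integrable martingale. Its increments have conditional variances at most
$\Gamma(u_{\delta_{k}})(\xi_{k})$. By (\ref{CTRL}) and the Markov property,
\[
\mathbb{E}^{x}N_{n}^{2}\leq\mathbb{E}^{x}A+\mathbb{E}^{x}\sum_{k<n}
[v_{\delta_{k}}(\xi_{k+1})-v_{\delta_{k}}(\xi_{k})].
\]
The last sum telescopes in the same way, and is at most
$\sum_{\delta\leq\delta_{n-1}}8\delta^{2}\leq43A$. Hence
$\mathbb{E}^{x}N_{n}^{2}\leq44\,\mathbb{E}^{x}A$, and Doob's inequality gives
the claim with $C=2\cdot10^{2}+2\cdot4\cdot44$. $\lozenge$

\subsection{Existence of a control for reversible Markov chains}

\begin{proposition}
\label{KEY}If the chain is reversible, every bounded function $\chi$ with
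$\mathcal{E}(\chi)\leq1$ is controlled by some $h$ with $\int h\,d\pi\leq15$.
\end{proposition}

\textbf{Proof.} Put $m=\Gamma(\chi)$, a bounded function with
$\int m\,d\pi\leq2$. We apply Lemma \ref{OBS} of the Appendix twice.

\smallskip

\textit{Construction of $u_{\delta}$.} Let $w_{\delta}$ minimize
\[
J_{\delta}(w)=\mathcal{E}(\chi-w)+\delta^{-2}\int mw^{2}d\pi
\quad\text{subject to }|w|\leq\delta.
\]
Up to the additive constant $\mathcal{E}(\chi)$, this is the problem of Lemma
\ref{OBS} with $g=-L\chi$, $p=m/\delta^{2}$ and $c=\delta$. Set
\[
u_{\delta}=\chi-w_{\delta},\qquad K_{\delta}=J_{\delta}(w_{\delta}),\qquad
b_{\delta}=\delta^{-2}\int mw_{\delta}^{2}\,d\pi.
\]
The residual in the lemma is
$r_{\delta}=-Lu_{\delta}-mw_{\delta}/\delta^{2}$, so
\begin{equation}
\delta|Lu_{\delta}|\leq m+\delta|r_{\delta}|. \label{DRIFT}
\end{equation}
We compare $w_{\delta}$ with $w_{\delta/2}$. Inequality (\ref{GAIN}) gives
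\[
\delta\Vert r_{\delta}\Vert_{1}\leq J_{\delta}(w_{\delta/2})-K_{\delta}
=K_{\delta/2}-\tfrac{3}{4}b_{\delta/2}-K_{\delta}.
\]
As $0\leq K_{\delta}\leq J_{\delta}(0)\leq1$, summing over $\delta$ yields
\begin{equation}
\sum_{\delta}\big(\delta\Vert r_{\delta}\Vert_{1}+\tfrac{3}{4}b_{\delta}\big)
\leq1. \label{SUM}
\end{equation}

\textit{Construction of $v_{\delta}$.} Fix $\delta$ and write $u=u_{\delta}$,
$w=w_{\delta}$ and $\nabla u=u(y)-u(x)$. Substituting
$\nabla\chi=\nabla u+\nabla w$, one checks that
\[
(\nabla u)^{2}+(\nabla w)^{2}=(\nabla\chi)^{2}+4w(x)\nabla u+2\nabla(w^{2})
-2(w(x)+w(y))\nabla\chi.
\]
Drop $(\nabla w)^{2}$ and integrate against $Q(x,dy)$. This gives
\begin{equation}
\Gamma(u)\leq m+4\delta|Lu|+2L(w^{2})-2g_{\delta}, \label{VAR}
\end{equation}
where $g_{\delta}(x)=\int(w(x)+w(y))\nabla\chi\,Q(x,dy)$. For bounded $z$, we
use the symmetry of $\mu$ to exchange $x$ and $y$ in the term containing
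$w(y)$:
\[
2\langle g_{\delta},z\rangle=-2\int w(x)\,\nabla\chi\,\nabla z\,d\mu
\leq\int\big(2w(x)^{2}(\nabla\chi)^{2}+\tfrac{1}{2}(\nabla z)^{2}\big)d\mu
=2\delta^{2}b_{\delta}+\mathcal{E}(z).
\]
Now let $z_{\delta}$ minimize $\mathcal{E}(z)-2\langle g_{\delta},z\rangle$
subject to $|z|\leq\delta^{2}$. This is Lemma \ref{OBS} with $p=0$ and
$c=\delta^{2}$, and the residual is $s_{\delta}=g_{\delta}+Lz_{\delta}$. By the
last display, the minimum is at least $-2\delta^{2}b_{\delta}$. Comparing
$z_{\delta}$ with $0$ in (\ref{GAIN}), we get
\begin{equation}
\Vert s_{\delta}\Vert_{1}\leq b_{\delta}. \label{RES}
\end{equation}
Put $v_{\delta}=2w_{\delta}^{2}+2z_{\delta}$, so that
$|v_{\delta}|\leq4\delta^{2}$. By (\ref{VAR}) and (\ref{DRIFT}),
\[
\Gamma(u_{\delta})\leq5m+4\delta|r_{\delta}|+2|s_{\delta}|+Lv_{\delta}.
\]
Together with (\ref{DRIFT}), this shows that
\[
h=1+5m+\sum_{\delta}\big(4\delta|r_{\delta}|+2|s_{\delta}|\big)
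\]
controls $\chi$. Finally, (\ref{SUM}) and (\ref{RES}) give
$\int h\,d\pi\leq1+10+4$. $\lozenge$

\bigskip

\textbf{Proof of Theorem \ref{MAIN}.} For $\psi\in\mathbb{L}^{2}(\pi)$ put
$H_{\psi}(x,y)=\psi(y)-Q\psi(x)$. The spectral theorem gives
\begin{equation}
\int H_{\psi}^{2}\,d\mu=\langle(I-Q^{2})\psi,\psi\rangle\leq2\mathcal{E}(\psi),
\qquad\mathcal{E}(Q\psi)\leq\mathcal{E}(\psi)\leq2\Vert\psi\Vert_{2}^{2}.
\label{SPEC}
\end{equation}
Take $\psi_{j}=\varphi_{j}(Q)f$, where
$\varphi_{j}(t)=(1-t)^{-1}\mathbf{1}_{\{t\leq1-1/j\}}$. By (\ref{KV}), as
$i,j\rightarrow\infty$,
\[
\Vert f-(I-Q)\psi_{j}\Vert_{2}\rightarrow0,\qquad
\mathcal{E}(\psi_{i}-\psi_{j})\rightarrow0,\qquad
\int H_{\psi_{j}}^{2}\,d\mu\rightarrow\sigma_{f}^{2}.
\]
By (\ref{SPEC}), these limits persist when each $\psi_{j}$ is replaced by a
bounded function within $1/j$ of it in $\mathbb{L}^{2}(\pi)$. Passing also to a
subsequence, we may assume that the $\psi_{j}$, $j\geq1$, are bounded and that
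$\mathcal{E}(\psi_{j+1}-\psi_{j})\leq4^{-j}$.

Again by (\ref{SPEC}), $H_{\psi_{j}}$ has a limit $H$ in
$\mathbb{L}^{2}(\mu)$, and $H$ satisfies the hypothesis of (B) with
$\sigma^{2}=\sigma_{f}^{2}$. So $M_{n}=\sum_{k=1}^{n}H(\xi_{k-1},\xi_{k})$ is a
martingale with stationary ergodic differences. Write
$\Delta_{k}(\chi)=\chi(\xi_{k})-\chi(\xi_{0})$. Summing the identity
\[
H_{\psi_{j}}(\xi_{l-1},\xi_{l})-(I-Q)\psi_{j}(\xi_{l})
=Q\psi_{j}(\xi_{l})-Q\psi_{j}(\xi_{l-1})
\]
over $1\leq l\leq k$ shows that
$M_{k}-S_{k}=\lim_{j}\Delta_{k}(Q\psi_{j})$ in $\mathbb{L}^{2}(\mathbb{P})$.
Let $\chi_{j}=2^{j}Q(\psi_{j+1}-\psi_{j})$. Then, for all $i,k\geq1$,
\[
|S_{k}-M_{k}|\leq2\sup|\psi_{i}|+\sum_{j\geq i}2^{-j}|\Delta_{k}(\chi_{j})|.
\]
This holds $\mathbb{P}$-almost surely, hence $\mathbb{P}^{x}$-almost surely
for $\pi$-almost every $x$.

Each $\chi_{j}$ is bounded and has $\mathcal{E}(\chi_{j})\leq1$. Let $h_{j}$
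be its control from Proposition \ref{KEY}, and put
$h=\sum_{j\geq1}2^{-j}h_{j}$, which is integrable. By the Cauchy-Schwarz
inequality, the square of the last series is at most
$2^{1-i}\sum_{j\geq1}2^{-j}\Delta_{k}(\chi_{j})^{2}$. Proposition \ref{MAX}
therefore gives, for $\pi$-almost every $x$ and all $i,n\geq1$,
\[
\frac{1}{n}\,\mathbb{E}^{x}\max_{1\leq k\leq n}(S_{k}-M_{k})^{2}
\leq\frac{8\sup|\psi_{i}|^{2}}{n}
+2^{2-i}C\cdot\frac{1}{n}\sum_{k=0}^{n-1}Q^{k}h(x).
\]
The averages on the right are bounded in $n$ almost everywhere by (A), and
they all have integral $\int h\,d\pi$. Letting $n\rightarrow\infty$ and then
$i\rightarrow\infty$ proves (\ref{APP}). By (\ref{APP}), the convergence in
(B) passes from $(M_{n})$ to $(S_{n})$. $\lozenge$

\section{Application to random walks on compact groups}

Let $G$ be a compact metrizable abelian group with Haar probability $\pi$, and
let $\nu$ be a symmetric probability on $G$. The kernel
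$Qf(x)=\int f(x+y)\nu(dy)$ is reversible. Each character $\gamma$ of $G$ is an
eigenfunction, with real eigenvalue $\hat{\nu}(\gamma)=\int\gamma\,d\nu$, and
the walk is ergodic exactly when $\hat{\nu}(\gamma)\neq1$ for all
$\gamma\neq1$. The measure $\rho_{f}$ is the sum of the masses
$|\hat{f}(\gamma)|^{2}$ placed at the points $\hat{\nu}(\gamma)$. Theorem
\ref{MAIN} thus removes the logarithmic factor from the corresponding
corollary of Cuny and Peligrad.

\begin{corollary}
Suppose that the walk is ergodic and that $f\in\mathbb{L}_{0}^{2}(\pi)$
satisfies
\[
\sum_{\gamma\neq1}\frac{|\hat{f}(\gamma)|^{2}}{1-\hat{\nu}(\gamma)}<\infty.
\]
Then the functional CLT for $(S_{n})$ holds from almost every starting point
in $G$.
\end{corollary}

For instance, take $G=\mathbb{R}/\mathbb{Z}$ and an irrational $a$, and let
the walk jump by $ka$ with probability $p_{k}=p_{-k}$, where $p_{1}>0$. The
condition becomes
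\[
\sum_{n\neq0}\frac{|\hat{f}(n)|^{2}}{\sum_{k}p_{k}\sin^{2}(\pi nka)}<\infty.
\]
Derriennic and Lin (2007) showed that it suffices for the quenched CLT when
$\sum_{k}k^{2}p_{k}<\infty$. The corollary requires no moment of $(p_{k})$.

\section{Appendix}

The following lemma is an elementary case of the theory of variational
inequalities (Lions and Stampacchia, 1967). It says that relaxing a constraint
$|w|\leq c$ lowers the minimum in proportion to the $\mathbb{L}^{1}$ norm of
the residual.

\begin{lemma}
\label{OBS}Assume that the chain is reversible. Let $g$ and $p\geq0$ be
bounded functions, let $c>0$, and put
\[
J(z)=\mathcal{E}(z)+\langle pz,z\rangle-2\langle g,z\rangle.
\]
Among the functions with $|z|\leq c$ everywhere, $J$ has a minimizer $w$. Its
residual $r=g+Lw-pw$ satisfies, for every bounded $z$,
\begin{equation}
J(z)-J(w)\geq2(c-\sup|z|)\,\Vert r\Vert_{1}. \label{GAIN}
\end{equation}
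\end{lemma}

\textbf{Proof.} The functional $J$ is convex and continuous on
$\mathbb{L}^{2}(\pi)$, so it attains its minimum on the bounded closed convex
set $\{|z|\leq c\}$. Choose a version $w$ of a minimizer with $|w|\leq c$
everywhere. Since $L$ is self-adjoint,
\[
J(w+\eta)-J(w)=-2\langle r,\eta\rangle+\mathcal{E}(\eta)
+\langle p\eta,\eta\rangle.
\]
For $0<t<1$ and $\eta=t(c\operatorname{sgn}r-w)$ we have $|w+\eta|\leq c$, so
the left side is nonnegative. Dividing by $t$ and letting $t\downarrow0$ gives
$\langle r,w\rangle\geq c\Vert r\Vert_{1}$. Taking instead $\eta=z-w$ gives
$J(z)-J(w)\geq2\langle r,w\rangle-2\langle r,z\rangle$, and (\ref{GAIN})
follows. $\lozenge$

\end{document}
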